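\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\x}{\mathbf{x}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Nonuniqueness in the final state problem]{Nonuniqueness in the final state problem for the defocusing wave equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the finite energy final state problem for the defocusing wave equation in three dimensions with power $3\le p<5$. Every free wave of finite energy is the final state of a solution, but two different solutions can have the same final state. Hence there is no wave operator on the energy space. The examples are complex valued for $3\le p<5$, and we also give real valued examples for $4<p<5$.
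\end{abstract}

\section{Introduction}
We study the equation
\begin{equation}\label{1.1}
u_{tt}-\Delta u+|u|^{p-1}u=0,\qquad u:\R\times\R^3\to\C,\qquad 3\le p<5,
\end{equation}
for solutions whose energy
\begin{equation}\label{1.2}
E(u)=\int \frac12|\nabla_{t,x}u|^2+\frac1{p+1}|u|^{p+1}\,dx
\end{equation}
is finite. These solutions are global and are determined by their initial data. A free wave $w$ with data in $\dot H^1\times L^2$ is the \emph{final state} of $u$ if
\begin{equation}\label{1.3}
\lim_{t\to\infty}\|\nabla_{t,x}(u-w)(t)\|_{L^2}=0.
\end{equation}
The final state problem asks whether each $w$ is the final state of exactly one $u$. This is what is needed to define the wave operator $w\mapsto u$, the first step in a scattering theory on the energy space. We show that existence holds and that uniqueness fails.

\begin{theorem}\label{t1}
Let $3\le p<5$.
\begin{enumerate}
\item[(a)] Every free wave of finite energy is the final state of a finite energy solution to \eqref{1.1}. If the free wave is real valued, the solution can be taken real valued.
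\item[(b)] There is a smooth, radial, complex valued free wave of finite energy that is the final state of two different finite energy solutions.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t2}
Let $4<p<5$. There is a real valued free wave of finite energy that is the final state of uncountably many real valued finite energy solutions to \eqref{1.1}.
\end{theorem}

Throughout the paper
\begin{equation}\label{1.4}
a=\frac2{p-1}\in\Big(\frac12,1\Big],\qquad s_c=\frac32-a.
\end{equation}
The map $u\mapsto\lambda^au(\lambda t,\lambda x)$ preserves \eqref{1.1} and the $\dot H^{s_c}\times\dot H^{s_c-1}$ norm, and it multiplies the energy by $\lambda^{2a-1}$.

\begin{remark}
By rescaling, the examples in both theorems can be given arbitrarily small energy.
\end{remark}

The scattering theory of \eqref{1.1} goes back to Strauss \cite{Str68,Str81}. The classical results require either the critical power or more than finite energy.

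\begin{proposition}\label{p1}
For $p=5$, the relation \eqref{1.3} is a bijection between finite energy solutions and finite energy free waves. For $3\le p<5$, solutions with finite energy and finite conformal energy scatter, and radial solutions with data in $\dot H^{s_c}\times\dot H^{s_c-1}$ scatter in that space.
\end{proposition}
\begin{proof}
The first statement is in \cite{BG99}, the second in \cite{Str68,GV87,Hid01}, and the third in \cite{Dod18a,Dod18b}.
\end{proof}

Wave operators on spaces of finite conformal energy were constructed in \cite{GV87,BSZ90,Hid01}. If $w$ has finite critical norm, the estimates of \cite{LS95} give a solution that is unique among those with finite critical Strichartz norms. Scattering under weaker weights was proved in \cite{She20,Yan22}. The energy space theory of Ginibre and Velo \cite{GV89} needs a nonlinearity that vanishes at least to fifth order at the origin, and so it excludes \eqref{1.1}. To our knowledge, uniqueness under \eqref{1.3} alone had not been decided for any $3\le p<5$.

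For the mass-subcritical Schr\"odinger equation, Nakanishi \cite{Nak01} obtained solutions with arbitrary $L^2$ final states by compactness, without uniqueness. See \cite{GSWY26} for that problem in weighted spaces. Theorem \ref{t1}(a) is an adaptation of Nakanishi's argument, and the substance of this paper is the nonuniqueness. It is unrelated to the nonuniqueness of singular weak solutions to the Cauchy problem in \cite{QZ26}, since our solutions lie in a class where the Cauchy problem is well-posed.\medskip

The proof of Theorem \ref{t1}(b) rests on an idea of Dodson \cite{Dod22}. He treats solutions of infinite conformal energy by writing $u=v+w$, with $w$ free, and estimating the conformal energy of $v$ alone. The error is sublinear in that energy, and scale invariance converts the resulting differential inequality into a polynomial bound for data of any size. We run this argument from $t=\infty$, for self-similar solutions in a light cone. These have infinite energy in the cone, but the energy becomes finite when the right free wave is subtracted. For $p=3$ the conformal inversion of the cone exchanges energy and conformal energy, so ours is the inverted form of his estimate.

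The bound shows that the self-similar solutions with a given final state have total Leray--Schauder degree one. We then find a radial solution whose index in a suitable symmetry class is $-1$, so it cannot be the only one. The use of degree theory for large self-similar solutions, and of their instability as a source of nonuniqueness, is due to Jia and \v{S}ver\'ak \cite{JS14,JS15} for the Navier--Stokes equations. Self-similar solutions with a rotating phase also appear in the blowup construction of \cite{CIP26}.\medskip

For Theorem \ref{t2} we keep the decomposition $u=v+w$ and estimate $v$ pointwise. As in \cite{Vis18,ABC22}, we start from an unstable solution of a forced equation. The instability is a parametric resonance; compare \cite{Leb05,CPR09}. We then replace the force by a free wave made of many small focusing pulses, in the spirit of the strange term of \cite{CM82}.

\begin{remark}
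We do not decide uniqueness among real valued solutions for $3\le p\le4$. Nor do we decide whether every finite energy solution has a final state.
\end{remark}

We write $\Box=\partial_t^2-\Delta$, $\partial=\nabla_{t,x}$, $u[t]=(u(t),u_t(t))$, $f(u)=|u|^{p-1}u$ and $F(u)=|u|^{p+1}/(p+1)$. The derivative $f'(u)$ is a real linear map of $\C$. The forward light cone is $\cC=\{|x|<t\}$.

\section{Strichartz estimates and existence}

\begin{theorem}[Strichartz estimates and the Cauchy problem]\label{t3}
If $6\le q<\infty$ and $\frac1k+\frac3q=\frac12$, then on any time interval containing $t_0$,
\begin{equation}\label{2.1}
\|v\|_{L^k_tL^q_x}+\|\partial v\|_{L^\infty_tL^2_x}\lesssim_q\|v[t_0]\|_{\dot H^1\times L^2}+\|\Box v\|_{L^1_tL^2_x}.
\end{equation}
For data in $(\dot H^1\cap L^{p+1})\times L^2$, equation \eqref{1.1} has a unique global solution with $u[\cdot]\in C(\R;\dot H^1\times L^2)$ and $u\in L^p_{t,\mathrm{loc}}L^{2p}_x$. Uniqueness also holds in domains of dependence. The energy is conserved, $\|u\|_{L^p_tL^{2p}_x(I\times\R^3)}\le C(E(u),|I|)$, and the integral of $|u|^{p+1}$ over any light cone is $\lesssim E(u)$.
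\end{theorem}
\begin{proof}
These facts are classical; see \cite{GV85,GV95,SS98}.
\end{proof}

The advanced solution of $\Box v=G$ is
\begin{equation}\label{2.2}
\cA G(t,x)=\int_t^\infty\frac{\sin((s-t)|\nabla|)}{|\nabla|}G(s)\,ds=\frac1{4\pi}\int_{\R^3}\frac{G(t+|y-x|,y)}{|y-x|}\,dy.
\end{equation}
Its values in $\cC$ depend only on the values of $G$ in $\cC$. Because $a>\frac12$,
\begin{equation}\label{2.3}
\|G(t)\|_{L^2}\lesssim t^{-a-\frac12}\quad\text{implies}\quad\|\partial\cA G(t)\|_{L^2}\lesssim t^{\frac12-a}.
\end{equation}

\begin{lemma}\label{l1}
Let $w$ be a free wave of finite energy and let $t_n\to\infty$. Suppose that $u_n$ are solutions to \eqref{1.1} with
\begin{equation}\label{2.4}
\|\partial(u_n-w)(t_n)\|_{L^2}+\|u_n(t_n)\|_{L^{p+1}}\to0.
\end{equation}
Then a subsequence converges in $L^2_{\mathrm{loc}}$ to a finite energy solution with final state $w$.
\end{lemma}
\begin{proof}
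We have $E(u_n)\to E_0:=\frac12\|\partial w(0)\|_{L^2}^2$. By the bounds in Theorem \ref{t3} and the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges in $L^2_{\mathrm{loc}}$ to a solution $u$, with $u_n[t]\rightharpoonup u[t]$ for every $t$. In particular $E(u)\le E_0$.

Let $\phi$ be a free wave with $C_c^\infty$ data, and put $\Omega(u,\phi)=\int u_t\phi-u\phi_t\,dx$. Then $\Omega(w,\phi)$ is constant, and $\frac d{dt}\Omega(u_n,\phi)=-\int f(u_n)\phi\,dx$. For $t\ge1$, the wave $\phi$ is $O(t^{-1})$ and is supported where $t-|x|=O(1)$. The bound on light cones and H\"older's inequality give, for $\tau\ge1$,
\[
\int_\tau^\infty\!\!\int|u_n|^p|\phi|\,dx\,dt\lesssim\Big(\int_\tau^\infty t^{1-p}\,dt\Big)^{\frac1{p+1}}\lesssim\tau^{-\frac{p-2}{p+1}}.
\]
Since $\phi[t]$ is bounded in $L^2\times\dot H^{-1}$, \eqref{2.4} gives $\Omega(u_n,\phi)(t_n)\to\Omega(w,\phi)$. It follows that $\Omega(u,\phi)(\tau)\to\Omega(w,\phi)$ as $\tau\to\infty$.

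Thus $S(-\tau)u[\tau]\rightharpoonup w[0]$ in $\dot H^1\times L^2$, where $S$ is the free propagator. Since $E(u)\le E_0$, the norm of $S(-\tau)u[\tau]$ does not exceed that of $w[0]$. The convergence is therefore strong.
\end{proof}

The next lemma reduces our constructions to the interior of a cone.

\begin{lemma}\label{l2}
Let $w$ be a free wave of finite energy and let $v=\cA G$. Assume that $|w|\lesssim t^{-a}$ and $\|G(t)\|_{L^2}\lesssim t^{-a-1/2}$ for $t\ge1$. Suppose that $v+w$ solves \eqref{1.1} in $\{t-|x|>T\}$ for some $T\ge1$. Then there is a finite energy solution that equals $v+w$ in this set and has final state $w$.
\end{lemma}
\begin{proof}
Take a real $\chi\in C_c^\infty(\R^3)$ equal to one on $|x|\le2$, and put $\chi_n=\chi(\cdot/n)$. Let $u_n$ be the solution with
\[
u_n[n]=\big(\chi_n(v+w)(n),\ \partial_t(v+w)(n)\big).
\]
Multiplication by $\chi_n$ is uniformly bounded on $\dot H^1$. Also $(1-\chi_n)w(n)\to0$ in $\dot H^1$, by approximation with compactly supported data. By \eqref{2.3} and the Sobolev and H\"older inequalities, $\|u_n(n)\|_{L^{p+1}}\lesssim n^{3/(p+1)-a}\to0$. So \eqref{2.4} holds with $t_n=n$.

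By uniqueness in domains of dependence, $u_n=v+w$ in $\{t-|x|>T,\ t\le n\}$. Now apply Lemma \ref{l1}.
\end{proof}

\section{The energy of the nonlinear part}
Fix $\kappa>0$ and set
\begin{equation}\label{3.1}
\beta=a-i\kappa,\qquad\gamma=1-a\in[0,\tfrac12),\qquad z=1-\beta=\gamma+i\kappa.
\end{equation}
Constants in this section may depend on $\kappa$. Let $B$ be the unit ball, and write $R=|y|$ and $\rho=1-|y|^2$. For a function $\Phi$ on $B$, put $\Phi^\sharp(t,x)=t^{-\beta}\Phi(x/t)$. Then $\Box\Phi^\sharp=t^{-2}(\cL\Phi)^\sharp$, where
\[
\cL=-\Delta+\sum_{j,k}y_jy_k\partial_j\partial_k+2(\beta+1)y\cdot\nabla+\beta(\beta+1).
\]
So $\Phi^\sharp$ solves \eqref{1.1} in $\cC$ exactly when
\begin{equation}\label{3.2}
\cL\Phi+f(\Phi)=0.
\end{equation}
The free wave that we subtract is a multiple of $W^\sharp$, where
\begin{equation}\label{3.3}
W=\frac{(1+R)^z-(1-R)^z}R,\qquad\cL W=0,\qquad|W|+\rho|\nabla W|\lesssim1.
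\end{equation}

For $g\in L^2(B)$, the function $G=1_{\cC}\,t^{-2}g^\sharp$ satisfies the hypothesis of \eqref{2.3}. By homogeneity, $\cA G=(\cG g)^\sharp$ in $\cC$ for a function $\cG g$ with $\cL\cG g=g$. Applying \eqref{2.1} on $1\le t\le2$ shows that $\cG$ maps $L^2(B)$ boundedly to $H^1(B)\cap L^{12}(B)$. Since $2p<12$, it is compact into $X=L^{2p}(B;\C)$, which we regard as a real Banach space. For $c\in\C$ define
\begin{equation}\label{3.4}
\Theta_c(\Psi)=\Psi+\cG f(cW+\Psi).
\end{equation}
This is a $C^1$ compact perturbation of the identity on $X$, and it commutes with $O(3)$.

\begin{lemma}\label{l3}
Let $0<\epsilon\le a-\frac12$ and $\Theta_c(\Psi)=0$. Put $v=\Psi^\sharp$, $w=cW^\sharp$ and $u=v+w$. Then
\begin{equation}\label{3.5}
\int_B\rho^\epsilon|\partial v(1,y)|^2+\rho^{\epsilon-1}|u(1,y)|^{p+1}\,dy\lesssim_\epsilon|c|^{p+1}.
\end{equation}
In addition, $\cL$ is injective on $H^1(B)$.
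\end{lemma}
\begin{proof}
Set $e_0=\frac12|\partial v|^2$, $e=e_0+F(u)$ and $J=\Re(\bar v_t\nabla v)$. Locally in $\cC$, both $\partial v$ and $\Box v=-f(u)$ are square integrable. Hence, in the sense of distributions,
\[
\partial_te-\operatorname{div}J=\Re(f(u)\bar w_t).
\]
The functions $e$ and $J$ are homogeneous of degree $-2a-2$. At $t=1$ the identity therefore reads
\begin{equation}\label{3.6}
(2a-1)e+\operatorname{div}(ye+J)=-\Re(f(u)\bar w_t).
\end{equation}

Test \eqref{3.6} with $(\rho^\epsilon-\delta)_+$, and write $B_\delta=\{\rho^\epsilon>\delta\}$. Since $|w_t|\lesssim|c|/\rho$,
\[
(2a-1)\int_{B_\delta}(\rho^\epsilon-\delta)e+2\epsilon\int_{B_\delta}\rho^{\epsilon-1}(R^2e+y\cdot J)\le C|c|\int_{B_\delta}\rho^{\epsilon-1}|u|^p.
\]
From $|J|\le e_0$ and $2R(1-R)\le\rho$ we get $2(R^2e+y\cdot J)\ge2R^2F(u)-\rho e_0$. Using $2\epsilon\le2a-1\le1$ and $\rho+R^2=1$, we obtain
\begin{equation}\label{3.7}
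\epsilon\int_{B_\delta}\rho^\epsilon e_0+2\epsilon\int_{B_\delta}\rho^{\epsilon-1}F(u)\le\delta\int_Be+C|c|\int_{B_\delta}\rho^{\epsilon-1}|u|^p.
\end{equation}
The last term is sublinear. Indeed $C|c||u|^p\le\epsilon F(u)+C_\epsilon|c|^{p+1}$, and $\rho^{\epsilon-1}$ is integrable. Moreover $\int_Be<\infty$, because $e$ contains the derivatives of $v$ and not those of $u$. Letting $\delta\to0$ proves \eqref{3.5}.

If $\Psi\in H^1(B)$ and $\cL\Psi=0$, the same computation without the nonlinearity gives $\partial\Psi^\sharp=0$. Hence $\Psi=0$.
\end{proof}

For a closed subgroup $\Gamma\subset O(3)$, let $X^\Gamma$ be the space of $\Gamma$-invariant elements of $X$. We use the Leray--Schauder degree as presented in \cite{Dei85}.

\begin{proposition}\label{p2}
For every $c$, the zeros of $\Theta_c$ form a bounded set. For every $\Gamma$, the degree of $\Theta_c$ on a large ball of $X^\Gamma$ is one.
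\end{proposition}
\begin{proof}
We bound the zeros uniformly for $|c|\le c_0$. Let $0<\delta\le\frac12$. By \eqref{3.5}, the $H^1\times L^2$ norm of $v[1]$ on $\{|x|<1-\delta/2\}$ is at most $N=C(\epsilon,c_0)\delta^{-\epsilon/2}$, and we may assume $N\ge1+c_0$. For $\tau\le\frac14$ let
\[
D_\tau=\{1-\tau\le t\le1,\ |x|<t-\delta/2\},\qquad Y(\tau)=\|u\|_{L_t^{2p/(p-3)}L^{2p}_x(D_\tau)}.
\]
Extend the data to $\R^3$, and use \eqref{2.1} and finite propagation speed. This gives
\[
Y(\tau)+\|u\|_{L^4_tL^{12}_x(D_\tau)}\lesssim N+\tau^{\frac{5-p}2}Y(\tau)^p.
\]
By continuity, the left side is $O(N)$ when $\tau$ is a small multiple of $N^{-2(p-1)/(5-p)}$. Each time slice of $D_\tau$ contains $\{|x|<(1-\delta)t\}$. Homogeneity then yields
\[
\|u(1)\|_{L^{12}(|y|<1-\delta)}\lesssim N\tau^{-1/4}\lesssim_{\epsilon,c_0}\delta^{-C_p\epsilon},
\]
where $C_p$ depends only on $p$. Choose $\epsilon$ with $C_p\epsilon<\frac1{2p}-\frac1{12}$. H\"older's inequality on the dyadic shells $1-|y|\sim\delta$ now bounds $u(1)$, and hence $\Psi$, in $X$.

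By homotopy invariance, $\Theta_c$ and $\Theta_0$ have the same degree. By \eqref{3.5} the only zero of $\Theta_0$ is $0$, and $\Theta_0'(0)=I$.
\end{proof}

\section{The index of radial solutions}
Let $Y_\ell$ be a real spherical harmonic of degree $\ell$. On functions $\phi(R)Y_\ell$, the operator $\cL$ acts as
\[
\cL_\ell\phi=-\frac1\mu(\mu\rho\phi')'+\Big(\frac{\ell(\ell+1)}{R^2}+\beta(\beta+1)\Big)\phi,\qquad\mu=R^2\rho^{-z}.
\]
The Frobenius exponents are $\ell$ and $-\ell-1$ at $R=0$, and $0$ and $z$ at $R=1$.

Let $\varphi$ solve $\cL_\ell\varphi=0$ with $\varphi/R^\ell\to1$ at the origin. Let $\chi$ be a nonzero solution that is analytic at $R=1$. Then $|\varphi|\lesssim R^\ell$, $|\chi|\lesssim R^{-\ell-1}$ and $|\varphi'|\lesssim\rho^{\gamma-1}$. By the injectivity in Lemma \ref{l3}, $\varphi'$ is not square integrable near $R=1$. So $\varphi$ and $\chi$ are independent, and we normalize $\chi$ by $\mu\rho(\varphi'\chi-\varphi\chi')=1$. Define
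\[
\cV g=\chi\int_0^R\varphi g\mu-\varphi\int_0^R\chi g\mu,\qquad\lambda(g)=\int_0^1\chi g\mu.
\]
For $|g|\lesssim R^\ell$ we have $\cL_\ell\cV g=g$ and
\begin{equation}\label{4.1}
R^{-\ell}|\cV g(R)|\lesssim\int_0^R\tilde R^{-\ell}|g(\tilde R)|(1-\tilde R)^{-\gamma}\,d\tilde R.
\end{equation}
Since $\int_R^1\chi g\mu=O(\rho^{1-\gamma})$, we also have
\begin{equation}\label{4.2}
(\cV g+\lambda(g)\varphi)'=O(1)\qquad\text{as }R\to1.
\end{equation}

Let $Q(R)$ be a bounded continuous family of real linear maps of $\C$. By \eqref{4.1}, the equation $\phi+\cV(Q\phi)=c\varphi$ is solved by its Neumann series. Its solution $\phi$ is the solution of $\cL_\ell\phi+Q\phi=0$ with $\phi/R^\ell\to c$ at the origin. Put
\begin{equation}\label{4.3}
T_\ell c=c+\lambda(Q\phi),\qquad D_\ell(Q)=\det{}_{\R}T_\ell.
\end{equation}
By \eqref{4.2}, $\phi-(T_\ell c)\varphi$ is Lipschitz near $R=1$. In particular $\phi Y_\ell\in H^1(B)$ if and only if $T_\ell c=0$. The Neumann series shows that $D_\ell$ is real analytic in $Q$ for the supremum norm, and continuous under bounded pointwise convergence. Also $D_\ell(0)=1$.

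If $\cK$ is compact and $I+\cK$ is invertible, the index of $I+\cK$ is $(-1)^n$, where $n$ is the total algebraic multiplicity of the eigenvalues of $\cK$ in $(-\infty,-1)$.

\begin{lemma}\label{l4}
Let $\cK=\cG Q$, and suppose that $D_\ell(Q)\ne0$. Then $I+\cK$ is invertible on the space of functions $\phi(R)Y_\ell$ in $X$, and its index there is the sign of $D_\ell(Q)$.
\end{lemma}
\begin{proof}
An element of the kernel lies in $H^1(B)$ and solves $\cL_\ell\phi+Q\phi=0$. It is therefore regular at the origin and has $T_\ell c=0$, so it vanishes. This proves invertibility.

Cutting $Q$ off near $R=0$ and $R=1$ changes $\cK$ in norm, and $D_\ell$, by as little as we please. So we may assume that $Q$ is supported in a compact interval $I_0\subset(0,1)$. The nonzero eigenvalues of $\cK$ and their multiplicities are then unchanged if $\cK$ is made to act on $C(I_0;\C)$.

By \eqref{4.2} and the injectivity of $\cL$, we have $\cK\phi=\cV(Q\phi)+\lambda(Q\phi)\varphi$. Hence
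\[
I+\cK=(I+\cV Q)(I+M\lambda Q),\qquad Mc=(I+\cV Q)^{-1}(c\varphi).
\]
The first factor has index one, since $I+\theta\cV Q$ is invertible for $0\le\theta\le1$. The second is a finite rank perturbation of the identity. Its index is the sign of $\det_{\R}(I_{\C}+\lambda QM)=D_\ell(Q)$.
\end{proof}

\begin{proposition}\label{p3}
If $\kappa$ is large, then \eqref{3.2} has a bounded radial $C^2$ solution $\Phi$ on $B$ such that $D_\ell(f'(\Phi))$ is nonzero for all $\ell$ and negative for some $\ell$.
\end{proposition}
\begin{proof}
\emph{Step 1. Change of variables.} Put
\[
\varepsilon=\frac1\kappa,\quad R=\tanh(\varepsilon s),\quad S=\frac{\sinh(\varepsilon s)}\varepsilon,\quad k=i+\varepsilon\gamma,\quad\Phi=\kappa^a\cosh^\beta(\varepsilon s)\,Z.
\]
The radial equation \eqref{3.2} becomes
\begin{equation}\label{4.4}
(SZ)''=(k^2+|Z|^{p-1})SZ,\qquad Z(0)=b,\quad Z'(0)=0,
\end{equation}
and we take $b\in[0,1)$. With $\psi=S\cosh^{-\beta}(\varepsilon s)\phi$, the equation $\cL_\ell\phi+f'(\Phi)\phi=0$ becomes
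\begin{equation}\label{4.5}
\psi''=k^2\psi+\ell(\ell+1)S^{-2}\psi+f'(Z)\psi.
\end{equation}
Both equations make sense at $\varepsilon=0$, where $S=s$. Their regular solutions depend continuously on $(\varepsilon,b)$ on bounded intervals.

For a solution of $\psi''=k^2\psi+q\psi$, with $q(s)$ real linear, set
\[
\alpha_\pm=\tfrac12e^{\mp ks}(\psi\pm\psi'/k),\qquad N=|\alpha_+|+e^{-2\varepsilon\gamma s}|\alpha_-|.
\]
Then $\alpha_\pm'=\pm e^{\mp ks}q\psi/(2k)$ and $|k|\ge1$, so
\begin{equation}\label{4.6}
|\psi|\le e^{\varepsilon\gamma s}N,\qquad N'\le\|q\|N,\qquad|\alpha_-'|\le e^{2\varepsilon\gamma s}\|q\|N.
\end{equation}
Let $N_Z$ be the quantity $N$ for $\psi=SZ$. Since $\gamma<1$ and $(p+1)\gamma<p-1$, we have, uniformly in $\varepsilon$ and for $s\ge1$,
\begin{equation}\label{4.7}
e^{2\varepsilon\gamma s}S^{-2}\lesssim s^{-2},\qquad e^{2\varepsilon\gamma s}|Z|^{p-1}\lesssim N_Z^{p-1}s^{-2}.
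\end{equation}

\emph{Step 2. Global bounds.} At $\varepsilon=0$, the function $Z$ is real and solves the nonlinear Helmholtz equation $Z''+\frac2sZ'+Z=f(Z)$. Its decay is known \cite{MMP17}, and we include the short proof. The function
\[
H=\tfrac12(Z')^2+\tfrac12Z^2-F(Z)
\]
is nonincreasing, so $|Z|\le b$. Next, the function $G=\frac12((sZ)')^2+\frac12s^2Z^2-s^2F(Z)$ is comparable to $N_Z^2$, and it is at least $\frac{p-1}{2(p+1)}s^2Z^2$. Thus
\[
G'=(p-1)sF(Z)\le\frac2s|Z|^{p-1}G.
\]
Inserting $|Z|\le b$ gives $|Z|\lesssim s^{b^{p-1}-1}$. Then $|Z|^{p-1}/s$ is integrable at infinity, and so $N_Z$ is bounded.

Fix $b_1<1$, and let $N_1\ge1$ bound $N_Z$ at $(0,b_1)$. By \eqref{4.6} and \eqref{4.7}, $N_Z'\lesssim s^{-2}N_Z^p$ for all parameters. So for $s_1$ large, $N_Z(s_1)\le2N_1$ implies $N_Z\le4N_1$ on $[s_1,\infty)$. This applies to all $(\varepsilon,b)$ near $(0,b_1)$.

By compactness, for each $b_0<1$ the solution $Z$ is global and $N_Z$ is uniformly bounded when $0\le b\le b_0$ and $\varepsilon$ is small. For $\varepsilon>0$ the corresponding profile $\Phi_b$ is then bounded.

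For these parameters, let $\psi$ solve \eqref{4.5} with $\psi/s^{\ell+1}\to c$ at the origin, and define
\[
\tilde T_\ell(\varepsilon,b)c=\lim_{s\to\infty}\alpha_-(s).
\]
By \eqref{4.6} and \eqref{4.7} the limit is uniform, so $\tilde T_\ell$ is continuous in $(\varepsilon,b)$. If $\varepsilon>0$ and $\phi$ is any function that is Lipschitz near $R=1$, the associated $\alpha_-$ is $O(e^{(2\gamma-2)\varepsilon s})$. Applying this to $\phi-(T_\ell c)\varphi$ shows that $\tilde T_\ell$ is $T_\ell$ followed by multiplication by a complex number. Therefore
\begin{equation}\label{4.8}
\det\tilde T_\ell(\varepsilon,b)<0\quad\text{implies}\quad D_\ell(f'(\Phi_b))<0.
\end{equation}

\emph{Step 3. The determinant at $\varepsilon=0$.} The real and imaginary parts of \eqref{4.5} now decouple into
\begin{equation}\label{4.9}
\psi''+\Big(1-\frac{\ell(\ell+1)}{s^2}-j|Z|^{p-1}\Big)\psi=0,
\end{equation}
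with $j=p$ and $j=1$ respectively. Write the regular solutions as $\psi_j=r_j\sin\vartheta_j$ and $\psi_j'=r_j\cos\vartheta_j$, with $r_j>0$ and $\vartheta_j(0+)=0$. Then
\[
\vartheta_j'=1-\big(\ell(\ell+1)s^{-2}+j|Z|^{p-1}\big)\sin^2\vartheta_j.
\]
As $s\to\infty$, $r_j$ has a positive limit $r_j^\infty$, and $\vartheta_j-s$ has a limit $\delta_j$ that is continuous in $b$. Since $\alpha_-=\frac i2r_je^{i(s-\vartheta_j)}$,
\begin{equation}\label{4.10}
\det\tilde T_\ell(0,b)=\tfrac14r_1^\infty r_p^\infty\cos(\delta_1-\delta_p).
\end{equation}
At $b=0$ we have $\delta_1=\delta_p$. By Sturm comparison, $\vartheta_1\ge\vartheta_p$ everywhere. The equation for $\vartheta_j$ is $\pi$-periodic in $\vartheta_j$, so the inequality $\vartheta_1\ge\vartheta_p+\pi$ persists once it holds at one point. Finally, $\lfloor\vartheta_j(s)/\pi\rfloor$ is the number of zeros of $\psi_j$ in $(0,s]$. Consequently $\delta_1-\delta_p\ge\pi$ as soon as some interval contains three zeros of $\psi_1$ and at most one zero of $\psi_p$.

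\emph{Step 4. Choice of $b$ and $\ell$.} Let $H_*=\frac12(\frac12-\frac1{p+1})$. As $b\to1$, we have $Z\to1$ in $C^1_{\mathrm{loc}}$, so $H\to2H_*$ locally uniformly. For fixed $b$, $H(s)\to0$ as $s\to\infty$. So there are points $s_b\to\infty$ with $H(s_b)=H_*$. Along a sequence $b\to1$, the translates $Z(s_b+\cdot)$ converge locally uniformly to a nonconstant periodic solution $\Pi$ of $\Pi''+\Pi=f(\Pi)$ with $|\Pi|<1$.

Let $\nu_j$ be the lowest periodic eigenvalue of $-\partial_s^2+j|\Pi|^{p-1}$. Then $\nu_1<\nu_p$, and testing with a constant gives $\nu_1<1$. Choose $\xi>0$ with $\nu_1<1-\xi^2<\nu_p$, and set $\ell=\lfloor\xi s_b\rfloor$. After translation by $s_b$, the coefficient in \eqref{4.9} converges locally uniformly to $1-\xi^2-j|\Pi|^{p-1}$.

The lowest Dirichlet eigenvalue of $-\partial_s^2+j|\Pi|^{p-1}$ on an interval exceeds $\nu_j$, and it tends to $\nu_j$ as the length tends to infinity. Fix a multiple $L$ of the period for which this eigenvalue, with $j=1$ on $(0,L)$, is less than $1-\xi^2$. For $b$ close to one along our sequence, $\psi_1$ then vanishes in each of the intervals $s_b+(nL,(n+1)L)$, $n=0,1,2$. On the other hand, $\psi_p$ vanishes at most once in $[s_b,s_b+3L]$.

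Thus $\delta_1-\delta_p\ge\pi$ for some $b$ and $\ell$. Fix this $\ell$. By continuity there is $b_0\in(0,1)$ at which $\delta_1-\delta_p=\pi$. By \eqref{4.10} and \eqref{4.8}, $D_\ell(f'(\Phi_{b_0}))<0$ for all large $\kappa$.

\emph{Step 5. Nondegeneracy.} Fix such a $\kappa$. With $\cV$ and $\varphi$ taken for $\ell=0$, the profiles solve
\begin{equation}\label{4.11}
\Phi_b+\cV f(\Phi_b)=\kappa^ab\,\varphi
\end{equation}
in the space of bounded continuous functions on $[0,1)$. The linearization is invertible by \eqref{4.1}. By the implicit function theorem, $b\mapsto\Phi_b$ is continuous on $[0,b_0]$.

We claim that $\Phi_b$ and $f'(\Phi_b)$ are real analytic in $b\in(0,b_0)$. For $p=3$ this holds because $f$ is a polynomial. For $p>3$ it suffices to show that $\inf|\Phi_b|>0$. In this case $\gamma>0$, and \eqref{4.4} gives
\begin{equation}\label{4.12}
\Im\big(\overline{SZ}\,(SZ)'\big)(s)=2\varepsilon\gamma\int_0^s|SZ|^2.
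\end{equation}
So $\Phi_b$ has no zero in $[0,1)$. By \eqref{4.2}, $\Phi_b'=O(\rho^{\gamma-1})$, so $\Phi_b$ extends continuously to $R=1$. If $\Phi_b(1)=0$, then $SZ$ and $(SZ)'$ are $O(e^{-\varepsilon\gamma s})$, which contradicts \eqref{4.12}. This proves the claim.

For each $n\ge0$, the function $D_n(f'(\Phi_b))$ is thus analytic on $(0,b_0)$ and tends to one as $b\to0$. These functions have only countably many zeros in all. Take $b$ close to $b_0$ and outside this countable set.
\end{proof}

\section{Proof of Theorem \ref{t1}}
\begin{proof}[Proof of part (a)]
Approximate $w$ in the energy norm by free waves $w_n$ with $C_c^\infty$ data. By the dispersive estimate there are $t_n\to\infty$ with $\|w_n(t_n)\|_{L^{p+1}}\to0$. Apply Lemma \ref{l1} to the solutions with $u_n[t_n]=w_n[t_n]$. If $w$ is real, take $w_n$ real.
\end{proof}

\begin{proof}[Proof of part (b)]
Take $\kappa$ and $\Phi$ from Proposition \ref{p3}. For $\ell=0$, the function $\varphi$ is a multiple of $W$. By \eqref{4.11} and \eqref{4.2}, there is $c\in\C$ with $\Psi_1=\Phi-cW\in H^1(B)$. Since $\cL$ is injective on $H^1(B)$, we have $\Theta_c(\Psi_1)=0$.

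Write $\Theta_c'(\Psi_1)=I+\cK$ and $D_\ell=D_\ell(f'(\Phi))$. The operator $\cK$ commutes with the projections onto spherical harmonics, so $I+\cK$ is invertible by Lemma \ref{l4}. The generalized eigenspaces of $\cK$ for eigenvalues below $-1$ span a finite dimensional space, which splits under these projections. Hence only finitely many $D_\ell$ are negative, and the index of $\Psi_1$ in $X^\Gamma$ is
\begin{equation}\label{5.1}
\prod_{\ell\ge0}(\operatorname{sgn}D_\ell)^{n_\ell(\Gamma)}.
\end{equation}
Here $n_\ell(\Gamma)$ is the dimension of the space of real $\Gamma$-invariant harmonics of degree $\ell$.

Let $\ell_0$ be the largest degree with $D_{\ell_0}<0$. Let $\Gamma_1=O(2)$ act on $(y_1,y_2)$, so that $n_\ell(\Gamma_1)=1$ for all $\ell$. If $\ell_0=0$, then \eqref{5.1} equals $-1$ for $\Gamma_1$. If $\ell_0\ge1$, let $\Gamma_2\subset\Gamma_1$ be the dihedral group of order $2\ell_0$. Then $n_\ell(\Gamma_2)=1+\lfloor\ell/\ell_0\rfloor$, so \eqref{5.1} has opposite signs for $\Gamma_1$ and $\Gamma_2$.

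In either case $\Psi_1$ has index $-1$ in some $X^\Gamma$. By Proposition \ref{p2}, $\Theta_c$ has a second zero $\Psi_2\ne\Psi_1$.

Choose $g\in C^\infty(\R)$ with $g(s)=0$ for $s\le\frac12$ and $g(s)=s^z$ for $s\ge1$. Put
\[
w=c\,\frac{g(t+|x|)-g(t-|x|)}{|x|},\qquad v_j=-\cA\big(1_{\cC}f((cW+\Psi_j)^\sharp)\big).
\]
Then $w$ is a smooth radial free wave, and $|w|\lesssim t^{-a}$ for $t\ge1$. It has finite energy because $\gamma<\frac12$ gives $g'\in L^2$. In $\{t-|x|>1\}$ we have $v_j+w=(cW+\Psi_j)^\sharp$, which solves \eqref{1.1}.

Lemma \ref{l2} now gives finite energy solutions $u_1$ and $u_2$ with final state $w$. In $\{t-|x|>1\}$ their difference is $(\Psi_1-\Psi_2)^\sharp$, which does not vanish identically there.
\end{proof}

\section{Proof of Theorem \ref{t2}}
In this section $4<p<5$, so $\frac12<a<\frac23$. We write $\x=(t,x)$. Let $\mathcal D$ be the space of real functions on $\cC$ with
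\[
\phi(2\x)=2^{-a}\phi(\x),\qquad\|\phi\|:=\|t^a\phi\|_{L^\infty(\cC)}<\infty.
\]
A \emph{potential} is a function $V$ with $t^{2-a}V\in\mathcal D$, and we set $[V]=\|\cA(t^{-a}|V|)\|$. On functions of $t$ alone, \eqref{2.2} reduces to
\begin{equation}\label{6.1}
\cA G(t)=\int_0^\infty sG(t+s)\,ds.
\end{equation}
Since $\cA$ preserves positivity, it follows that $[V]\lesssim\|t^2V\|_{L^\infty}$.

Let $\cC_0=\cC\cap\{1\le t<2\}$. We identify a function $\phi$ on $\cC\cap\{t\ge1\}$ with the sequence $\phi_k=2^{ka}\phi(2^k\cdot)|_{\cC_0}$, $k\ge0$. For a potential $V$,
\[
(\cA(V\phi))_k=\sum_{n\ge0}K_n\phi_{k+n},
\]
where the $K_n$ act on $L^\infty(\cC_0;\C)$ with norm $O(2^{-na})$. Put $K_V(\zeta)=\sum K_n\zeta^n$ for $|\zeta|<2^a$. For $|\zeta|\le1$ this operator has norm $O([V])$. Call $\zeta$ \emph{singular} if $I+K_V(\zeta)$ is not invertible. Call $V$ \emph{unstable} if it has a singular point with $|\zeta|<1$.

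\begin{lemma}\label{l5}
\begin{enumerate}
\item[(i)] Singular points are isolated and nonzero, and $I+K_V(\zeta)$ has a nontrivial kernel at each of them.
\item[(ii)] If $V$ is unstable and $[\tilde V-V]$ is small enough, then $\tilde V$ is unstable.
\item[(iii)] There is a smooth, positive, unstable potential $V(t)$ for which $\zeta=1$ is not singular.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) On $\cC\cap\{1\le t\le T\}$, the operator $\cA V$ is compact from $L^\infty$ to $L^1$, by the energy estimate. The operator $(\cA V)^2$ is bounded from $L^1$ to $L^\infty$, because the kernel of $\cA^2$ is a constant times the indicator function of a solid cone. So every Taylor coefficient of $K_V(\zeta)^3$ is compact, and hence so is $K_V(\zeta)^3$. By \eqref{6.1}, $K_V(0)=K_0$ is quasinilpotent. The assertions follow from the analytic Fredholm theorem for $I+K_V(\zeta)^3$, and from the Fredholm alternative for operators with a compact power.

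(ii) Surround a singular point $\zeta_0$ of $V$ by a small circle in the unit disc on which $(I+K_V)^{-1}$ has norm at most $M$. If $[\tilde V-V]$ is small, then $(I+K_{\tilde V})^{-1}$ has norm at most $2M$ on that circle. If $\tilde V$ had no singular point inside, the maximum principle would give the same bound at $\zeta_0$. Then $I+K_V(\zeta_0)$ would be invertible, a contradiction.

(iii) Take a smooth $q>0$ of period $\log2$ such that $y''+qy=0$ has a nonzero solution with $y(\tau+\log2)=\nu y(\tau)$ and $|\nu|<1$. Mathieu's equation in its first instability region is an example. Set
\[
V=t^{-2}\big(\tfrac14+n^2q(n\log t)\big),\qquad\phi=t^{1/2}y(n\log t).
\]
Then $\phi''+V\phi=0$, and $\phi_k=\zeta^k\phi_0$ with $\zeta=2^{a+1/2}\nu^n$. For a large integer $n$ we have $|\zeta|<1$, and \eqref{6.1} gives $\phi+\cA(V\phi)=0$. So $V$ is unstable.

The spectrum of $K_V(1)$ is countable. Multiplying $V$ by a suitable constant near one therefore makes $\zeta=1$ nonsingular, and this preserves instability by (ii).
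\end{proof}

The next lemma shows that the self-interaction of a free wave can imitate a given force.

\begin{lemma}\label{l6}
Let $H(t)$ be smooth and real, with $H(2t)=2^{-a-2}H(t)$, and let $\eta>0$. There is a real free wave $w_0$ with $C_c^\infty$ data such that
\[
w=\sum_{k\in\mathbb Z}2^{-ka}w_0(2^{-k}\cdot)
\]
splits in $\cC$ as $w^1+w^2$, with $w^1,w^2\in\mathcal D$ and
\begin{equation}\label{6.2}
\|\cA(f(w^1)+H)\|+\big[\,|w^1|^{p-1}\big]+\|w^2\|\le\eta.
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1. One pulse.} For real $g\in C_c^\infty(\R)$ supported in $[0,2]$, the free wave
\[
P=\frac{g(t+|x|)-g(t-|x|)}{|x|}
\]
is $O(\langle\x\rangle^{-1})$ and is supported in $\{\,||t|-|x||\le2\}$. Since $p>4$, it lies in $L^{p-1}(\R^4)\cap L^p(\R^4)$.

We can arrange that $\int f(P)>0$. Take $0\le g\le1$ with $g'\ge-2$ and $g=1$ on $[\tau,1]$. The negative part of $P$ is then bounded in $L^p$ uniformly in $\tau$. On the other hand, $P=1/|x|$ when $2\tau\le|x|\le\frac12$ and $|t|\le|x|/2$. So the $L^p$ norm of the positive part tends to infinity as $\tau\to0$. Fix such a $P$.

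\emph{Step 2. Many pulses.} Let $\delta=\frac14(\frac12-\frac2p)$. For small $\sigma>0$ put
\[
h=\sigma^{\frac12+\delta},\qquad d=\sigma^{\frac12+2\delta},\qquad A=(h/\sigma)^{4/p},
\]
choosing $\sigma$ so that $1/h$ is an integer. Then $\sigma\ll d\ll h$ and $A\to\infty$ as $\sigma\to0$. Moreover
\begin{equation}\label{6.3}
A^p\sigma^2=\sigma^{4\delta},\qquad A^2h^{-4}\sigma^3=(A\sigma/d)^2\le\sigma^{4\delta}.
\end{equation}

Divide $\mathcal Q=[1,2]\times[-3,3]^3$ into cubes $Q_j$ of side $h$. Let $\x_j$ be uniformly distributed in the concentric cube of side $h-4d$. Let $\xi_j$ take the values $2$ and $-1$ with probabilities $\frac13$ and $\frac23$. All these variables are independent. Note that $\mathbb E\xi_j=0$, while $\mathbb Ef(\xi_j)>0$. Define bounded real numbers $c_j$ by
\[
f(c_j)\,\mathbb Ef(\xi_j)\int f(P)=-H(\text{center of }Q_j),
\]
and put
\[
P_j=Ac_j\xi_jP\Big(\frac{\x-\x_j}\sigma\Big),\qquad w_0=\sum_jP_j.
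\]
Let $0\le\chi\le1$ be smooth, equal to one for $|\x|\le1$, and supported in $|\x|<2$. Set $P_j^1=\chi((\x-\x_j)/d)P_j$ and $P_j^2=P_j-P_j^1$, and let $w_0^i=\sum_jP_j^i$. Each $P_j^1$ is supported in the interior of $Q_j$, so these supports are disjoint.

\emph{Step 3. Expectations.} Since $A^p\sigma^4=h^4$, we have
\[
\mathbb E|w_0^1|^p\lesssim1_{\mathcal Q},\qquad\mathbb E|w_0^1|^{p-1}\lesssim A^{-1}1_{\mathcal Q},\qquad\mathbb Ew_0^2=0.
\]
At points of $\mathcal Q$ at distance at least $4d$ from the faces of the cubes, $\mathbb Ef(w_0^1)=-H+o(1)$ uniformly as $\sigma\to0$. For $\x\in\cC$ with $t\le2$, the remaining points correspond in \eqref{2.2} to a set of $y$ of measure $O(d/h)$. Their contribution is thus $O((d/h)^{2/3})$. Hence
\[
\mathbb E\,\cA(f(w_0^1)+1_{\mathcal Q}H)\to0,\qquad\mathbb E\,\cA(|w_0^1|^{p-1})\to0,
\]
uniformly in $\cC$.

\emph{Step 4. Fluctuations.} For fixed $\x$, each of
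\begin{equation}\label{6.4}
\cA f(w_0^1)(\x),\qquad\cA(|w_0^1|^{p-1})(\x),\qquad\langle\x\rangle w_0^2(\x)
\end{equation}
is a sum of independent variables indexed by $j$. We consider the first two only for $\x\in\cC$ with $t\le2$, since they vanish for $t>2$.

In the first two sums, each term is $O(A^p\sigma^2)$ by \eqref{2.2}, and the expected absolute values of the terms add up to $O(1)$. In the third, each term is $O(A\sigma/d)$, and the total variance is at most a constant times
\[
A^2h^{-4}\langle\x\rangle^2\int_{\mathcal Q}P\Big(\frac{\x-\x'}\sigma\Big)^2d\x'\lesssim A^2h^{-4}\sigma^3.
\]
By \eqref{6.3}, in all three cases the terms are $O(\sigma^{2\delta})$ and the variance is $O(\sigma^{4\delta})$. By Bernstein's inequality, a deviation from the mean larger than $\sigma^\delta$ has probability at most $2\exp(-c\sigma^{-\delta})$.

On $|\x|\le\sigma^{-12}$, the functions \eqref{6.4} have Lipschitz constants bounded by a fixed power of $1/\sigma$. Take a union bound over a net with polynomially many points. This gives a realization for which all three deviations are at most $2\sigma^\delta$ throughout that region. For $|\x|\ge\sigma^{-12}$, the triangle inequality gives $|w_0^2|\lesssim h^{-4}A\sigma/|\x|\lesssim\sigma|\x|^{-3/4}$.

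\emph{Step 5. Summing over scales.} For this realization, in $\cC$,
\[
|\cA(f(w_0^1)+1_{\mathcal Q}H)|+\cA(|w_0^1|^{p-1})\le o(1)1_{t\le2},\qquad|w_0^2|\le o(1)\langle\x\rangle^{-3/4}.
\]
Let $w^i=\sum_k2^{-ka}w_0^i(2^{-k}\cdot)$. The terms of $w^1$ have disjoint supports, and the sets $2^k\mathcal Q$ tile $\cC$. Since $0<a<\frac34$, we have in $\cC$
\[
\sum_{2^{k+1}\ge t}2^{-ka}+\sum_{k}2^{-ka}\langle2^{-k}\x\rangle^{-3/4}\lesssim t^{-a}.
\]
This proves \eqref{6.2} for small $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Take $V$ from Lemma \ref{l5}(iii). Let $m(t)=(V/p)^{1/(p-1)}$ and $H=m''+f(m)$. Then $m\in\mathcal D$ and $f'(m)=V$, and \eqref{6.1} gives $m=\cA(H-f(m))$. Take $w$ from Lemma \ref{l6}, with $\eta$ small.

We first find $e\in\mathcal D$ such that $U=w+m+e$ satisfies $U=w-\cA f(U)$ in $\cC$. This amounts to
\begin{equation}\label{6.5}
e+\cA(Ve)=-\cA(f(w^1)+H)-\cA\mathcal N(e),
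\end{equation}
where $\mathcal N(e)=f(w+m+e)-f(w^1)-f(m)-Ve$. Let
\[
\omega=|w^1|^{p-1}+t^{a-2}(|w^1|+|w^2|).
\]
For every $\tau>0$ we have $t^{a-2}|w^1|\le\tau t^{-2}+\tau^{2-p}|w^1|^{p-1}$. So $[\omega]\to0$ as $\eta\to0$. For $\|e\|\le1$ and $\eta\le1$,
\begin{equation}\label{6.6}
|\mathcal N(0)|\lesssim t^{-a}\omega,\qquad|f'(w+m+e)-V|\lesssim\omega+t^{-2}\|e\|,
\end{equation}
with constants independent of $\eta$.

The operator on the left of \eqref{6.5} is $I+K_V(1)$, which is invertible on $\mathcal D$. By \eqref{6.2}, \eqref{6.6} and the contraction principle, \eqref{6.5} has a solution with $\|e\|\to0$ as $\eta\to0$. Then $[f'(U)-V]\to0$ as well. By Lemma \ref{l5}(ii), we can fix $\eta$ so that $\tilde V=f'(U)$ is unstable.\medskip

Let $\zeta_0$ be a singular point of $\tilde V$ of least modulus, so that $0<|\zeta_0|<1$. Let $\phi_0\ne0$ lie in the kernel of $I+K_{\tilde V}(\zeta_0)$. Normalize it so that $\int_\Sigma\phi_0=1$ for some compact set $\Sigma\subset\cC_0$. The function $\phi$ with $\phi_k=\zeta_0^k\phi_0$ solves $\phi+\cA(\tilde V\phi)=0$.

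Fix $\varrho$ with $|\zeta_0|^2<\varrho<|\zeta_0|$. Consider real functions on $\cC\cap\{t\ge1\}$ with the norm $\sup_{k\ge0}\varrho^{-k}\|\psi_k\|_{L^\infty}$. The Taylor series of $(I+K_{\tilde V}(\zeta))^{-1}$ converges absolutely at $\zeta=\varrho$. Hence $I+\cA\tilde V$ is invertible on this space.

For small real $\theta$, put $U_\theta=U+\theta\Re\phi+\psi$. The equation $U_\theta=w-\cA f(U_\theta)$ reads
\[
\psi+\cA(\tilde V\psi)=-\cA\big(f(U_\theta)-f(U)-\tilde V(U_\theta-U)\big).
\]
The right side is quadratic in $\theta\Re\phi+\psi$, and $|\zeta_0|^2<\varrho$. The contraction principle therefore gives a solution with $\|\psi_k\|_{L^\infty}\lesssim\theta^2\varrho^k$. For $\theta\ne\theta'$,
\begin{equation}\label{6.7}
\int_\Sigma(U_\theta-U_{\theta'})_k=(\theta-\theta')\Re\zeta_0^k+O(\varrho^k),
\end{equation}
which is nonzero for infinitely many $k$.\medskip

Finally, let $w_+=\sum_{k\ge0}2^{-ka}w_0(2^{-k}\cdot)$. Its $k$th term has energy norm $O(2^{k(1/2-a)})$, so $w_+$ is a free wave of finite energy. Since $|w_0|\lesssim\langle\x\rangle^{-1}$, we have $|w_+|\lesssim t^{-a}$. By Huygens' principle there is $T\ge1$ such that $w=w_+$ in $\{t-|x|>T\}$.

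The function $G=-1_{\cC}f(U_\theta)$ satisfies $\|G(t)\|_{L^2}\lesssim t^{-a-1/2}$ for $t\ge1$. By Lemma \ref{l2}, there is a real finite energy solution $u_\theta$ that has final state $w_+$ and equals $U_\theta$ in $\{t-|x|>T\}$. This set contains $2^k\Sigma$ for all large $k$. By \eqref{6.7}, the solutions $u_\theta$ are pairwise distinct.
\end{proof}

\end{document}
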